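\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TC}{\textsc{Triangle-Cast}}
\newcommand{\LC}{\textsc{Linear Cut}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\optf}{\mathrm{OPT}_{\mathrm{frac}}}
\newcommand{\gdir}{\gamma_{\mathrm{dir}}}
\newcommand{\gund}{\gamma_{\mathrm{und}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\vol}{vol}
\newcommand{\algobox}[1]{\begin{center}\fbox{\begin{minipage}{0.9\linewidth}#1\end{minipage}}\end{center}}

\title{Tight Approximations and Flow-Cut Gaps\\ for Triangle-Cast and Linear Cut}
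\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the flow-cut gap and the approximability of the \TC{} problem. The input is an edge-weighted graph with sources $s_1,\dots,s_k$ and sinks $t_1,\dots,t_k$, and we must delete edges of least total weight so that $s_i$ cannot reach $t_j$ whenever $i\le j$. In directed graphs the problem is equivalent to \LC{} and is also called skew multicut. The flow-cut gap was known to be $O(\log k)$. Chekuri and Madan \cite{CM17} asked whether it is constant, in directed or in undirected graphs, and how well the problem can be approximated. Using a threshold rounding similar to the one that Chekuri and Ene \cite{CE11} used for submodular multiway partition, we prove the following.
\begin{itemize}
\item In directed graphs the gap is $\Theta(\log\log k)$, and there is a $(2+o(1))\ln\ln k$-approximation. Under the Unique Games Conjecture this ratio is optimal up to a constant factor.
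\item In undirected graphs the gap is $\Theta(2^{\log^* k})$. Under the same conjecture the $2$-approximation of \cite{CM17}, which uses a different relaxation, is optimal.
\end{itemize}
The first result also completes the characterization of the classes of demand graphs for which directed multicut has a bounded flow-cut gap.
\end{abstract}

\section{Introduction}
This paper is about the following cut problem, in directed and in undirected graphs.

\medskip\noindent
\TC. We are given a graph $G=(V,E)$ with non-negative edge weights $w$ and distinct terminals $s_1,\dots,s_k,t_1,\dots,t_k$. The goal is to find a minimum-weight set $E'\subseteq E$ such that $G-E'$ has no path from $s_i$ to $t_j$ for any $i\le j$.

\medskip\noindent
\textbf{Motivation and Related Problems:}
The problem has arisen independently several times. Chekuri, Kamath, Kannan and Viswanath \cite{CKKV15} gave it its name. They showed that its directed flow-cut gap bounds the advantage of network coding over routing for unicast with a delay constraint, and they proved that this gap is $O(\log k)$. Erbacher et al.\ \cite{EJTT14}, motivated by network security, studied \LC: given a directed graph with terminals $\tau_1,\dots,\tau_{k+1}$, destroy all paths from $\tau_i$ to $\tau_j$ for $i<j$. The two directed problems are equivalent (see Appendix~\ref{app}). The vertex-deletion version is the central subroutine of the fixed-parameter algorithm for directed feedback vertex set \cite{CLLOR08}.

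\TC{} is also the case that has blocked our understanding of how the demand graph affects directed multicut. In multicut a loopless demand graph $H$ lists the ordered pairs to be separated. If $H$ is complete, there is a $2$-approximation \cite{NZ01}. If $H$ is a matching with $r$ edges, the flow-cut gap can be arbitrarily close to $r$ \cite{SSZ04}. Following Chekuri and Madan \cite{CM17}, an \emph{induced $r$-matching-extension} in $H$ consists of distinct vertices $s_1,\dots,s_r$ and distinct vertices $t_1,\dots,t_r$ such that $(s_i,t_i)\in H$ for all $i$ and $(s_i,t_j)\notin H$ for all $i>j$. They proved that if $H$ has no such structure, then the gap is at most $r-1$ and there is a matching rounding algorithm. The demand graph of \TC{} has a large matching-extension, although it has no induced matching with two edges. They raised two questions.
\begin{enumerate}
\item How well can \TC{} be approximated in directed and in undirected graphs, and is its flow-cut gap $O(1)$ in either case?
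\item Does directed multicut have an $r$-approximation for every fixed demand graph without an induced matching of size $r$?
\end{enumerate}
To our knowledge, the best bounds on both gaps have remained $O(\log k)$ from above and a constant from below. We answer both questions.

\medskip\noindent
\textbf{The relaxation as a fractional labeling.}
The standard relaxation assigns a length $x_e$ to each edge. It can be solved in polynomial time, and its dual is a maximum multicommodity flow problem.
\[
\boxed{\quad\min\ \sum_{e\in E}w_ex_e\qquad\text{subject to}\qquad
\dist_x(s_i,t_j)\ge1\ \ \forall\, i\le j,\qquad x\ge0.\quad}
\]
Let $\optf$ be its value and let $\opt$ be the integral optimum. The flow-cut gaps $\gdir(k)$ and $\gund(k)$ are the suprema of $\opt/\optf$ over directed and undirected instances. Both are non-decreasing in $k$, since we may add isolated terminals.

It is useful to view a solution as a labeling $\ell:V\to[K]$, where $[K]=\{1,\dots,K\}$. We say that $\ell$ \emph{cuts} a directed edge $(u,v)$ if $\ell(u)<\ell(v)$, and an undirected edge $uv$ if $\ell(u)\ne\ell(v)$. The \emph{cost} of $\ell$ is the weight of the edges it cuts. A \emph{fractional labeling} gives each vertex $v$ a probability distribution $\mu_v$ on $[K]$, with distribution function $F_v(c)=\mu_v([c])$. It is \emph{compatible} with lengths $x$ if
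\[
F_u(c)-F_v(c)\le x_e\qquad\text{for every edge $e=(u,v)$ and every $c$.}
\]
For an undirected edge we require this in both directions. A label $c$ is \emph{admissible} for $v$ if $F_v(c)>0$ and $F_v(c-1)<1$. This says that $c$ lies between the least and the greatest label in the support of $\mu_v$.

Given a feasible $x$, put $K=k+1$, $F_v(0)=0$, $F_v(K)=1$, and
\begin{equation}\label{eq:cdf}
F_v(c)=\max\Big\{0,\ 1-\min_{i\le c}\dist_x(s_i,v)\Big\}\qquad(1\le c\le k).
\end{equation}
This is compatible with $x$ by the triangle inequality. Since $F_{s_i}(i)=1$ and $F_{t_j}(j)=0$, an admissible labeling has $\ell(s_i)\le i$ and $\ell(t_j)\ge j+1$. Labels do not increase along uncut edges. Hence \emph{the edges cut by any admissible labeling form a feasible solution}.

Let $\tow(0)=1$ and $\tow(j)=2^{\tow(j-1)}$, and let $\log^*k$ be the least $j$ with $\tow(j)\ge k$. Our results are as follows.

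\begin{theorem}\label{thm:dir}
We have $\gdir(k)=\Theta(\log\log k)$. A solution to directed \TC{} of weight at most $(2+o(1))\ln\ln k\cdot\optf$ can be found in deterministic polynomial time.
\end{theorem}

\begin{theorem}\label{thm:und}
We have $\gund(k)=\Theta(2^{\log^*k})$.
\end{theorem}

\begin{theorem}\label{thm:hard}
Assume the Unique Games Conjecture (UGC) and $\mathrm{P}\ne\mathrm{NP}$. There is a constant $c>0$ such that, for every sufficiently large fixed $k$, directed \TC{} has no polynomial-time $(c\log\log k)$-approximation. When $k$ is part of the input, undirected \TC{} has no polynomial-time $(2-\eps)$-approximation for any fixed $\eps>0$.
\end{theorem}

The directed statements hold equally for \LC. Under its assumptions, Theorem~\ref{thm:hard} gives a negative answer to the second question already for $r=2$, even if the ratio $r$ is replaced by any constant. In fact the sufficient condition of \cite{CM17} is also necessary.

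\begin{corollary}\label{cor:class}
Let $\mathcal H$ be a class of directed demand graphs. Directed multicut with demand graphs in $\mathcal H$ has a bounded flow-cut gap if and only if, for some $r$, no member of $\mathcal H$ has an induced $r$-matching-extension. Assuming UGC and $\mathrm{P}\ne\mathrm{NP}$, the same condition characterizes the existence of a constant-factor approximation.
\end{corollary}

\begin{remark}
A proof of UGC has recently been announced \cite{OpenAI26}. With it, our hardness results need only $\mathrm{P}\ne\mathrm{NP}$. The proofs of Theorems~\ref{thm:dir} and~\ref{thm:und} are unconditional and self-contained.
\end{remark}

\subsection{Overview of the algorithms and the main technical result}
Fix $c$ and consider the set $\{v:F_v(c)\ge\theta\}$ for a uniformly random threshold $\theta$. Its expected cut value is the Lov\'asz extension of the cut function at the vector $(F_v(c))_{v\in V}$, and this is at most $\optf$. Paying this for every $c$ loses a factor of $k$. Binary search over the labels loses a factor of $\log_2 k$.

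To do better we use a rule that resembles the half-rounding of Chekuri and Ene \cite{CE11}. They choose $\theta>1/2$ and allocate a vertex to a terminal if that terminal holds at least $\theta$ of its mass. The unallocated vertices are kept together and given to a single terminal. We make a similar split at each step of the binary search, with the lower and upper labels in the role of two terminals. The middle label is admissible for \emph{every} unallocated vertex, so the unallocated set can take that label and leave the recursion. For a suitable distribution of $\theta$, the edges that leave pay for almost all of the edges that are cut. The loss is then logarithmic in the depth of the search.

In undirected graphs only equality of labels matters, and we can choose the stopping depth directly. The analysis in \cite{CE11} is organized around the largest mass that a vertex gives to one terminal. We record an analogous quantity at every level of the search tree. The record is itself a fractional labeling, whose labels are the levels, and we round it recursively. Each round takes a logarithm of the number of labels and roughly doubles the edge lengths.

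Our main technical result shows that both losses are necessary. Let $Q(K,n)$ be the set of non-decreasing sequences $q=(q_1,\dots,q_n)$ in $[K]^n$. We think of $q$ as the uniform distribution on its entries. Two sequences $u,v$ \emph{interlace} if
\[
\max\{u_j,v_j\}\le\min\{u_{j+1},v_{j+1}\}\qquad(1\le j<n).
\]
Their distribution functions then differ by at most $1/n$. A \emph{selector} is a map $\ell:Q(K,n)\to[K]$ with $q_1\le\ell(q)\le q_n$ for all $q$. It is \emph{monotone} if $\ell(u)\le\ell(v)$ whenever $u\le v$ coordinatewise.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(a)] For every sufficiently large even $n$ there are $K\le2^{6^n}$ and a distribution on interlacing pairs $(u,v)$ in $Q(K,n)$ such that $\Pr[\ell(u)\ne\ell(v)]\ge1/3$ for every monotone selector $\ell$.
\item[(b)] For every $n=2^j$ with $j\ge1$ there are $K$ with $2K^n\le\tow(j+5)$ and a distribution on interlacing pairs $(u,v)$ in $Q(K,n)$ such that $\Pr[\ell(u)\ne\ell(v)]\ge1/2$ for every selector $\ell$.
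\end{enumerate}
\end{theorem}

Directed edges of length zero can enforce monotonicity. This is the reason the two gaps differ.

\subsection{Discussion and other related work}
B\'erczi, Chandrasekaran, Kir\'aly and Madan \cite{BCKM20} settled \LC{} with three terminals, for which the tight ratio under UGC is $\sqrt2$. Chekuri and Madan \cite{CM17} obtained their undirected $2$-approximation by a reduction to uniform metric labeling \cite{KT02}. They also showed that under UGC the directed approximability equals the flow-cut gap for each fixed $k$, and we use that theorem. For arbitrary demands the directed gap is polynomial in $|V|$; see \cite{CK09,BS26}.

Our directed algorithm resembles that of \cite{CE11} in the rounding scheme and the treatment of the unallocated vertices as one part. We do not use its submodular inequality. Our charging argument instead uses an exponentially distributed threshold, as in region growing \cite{GVY96,Bartal96}.

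Choosing an admissible label in a stable way is close to the \emph{interior point problem} of differential privacy, and we borrow several ideas from that literature. Recursion on the levels of a binary tree is due to Beimel, Nissim and Stemmer \cite{BNS13}; see also \cite{BNSV15,ILPS22}. Cohen, Lyu, Nelson, Sarl\'os and Stemmer \cite{CLNSS23} showed that $2^{\log^*K}$ is, up to lower-order factors, the right rate for private quasi-concave optimization. They too compare data sets through their distribution functions. The construction for Theorem~\ref{thm:main}(b) is an adaptation of their doubling version of the construction of Bun et al.\ \cite{BNSV15}. Our contribution in the undirected case is the connection to multicut, together with bounds on separation probabilities that match up to a constant factor.

The proof of Theorem~\ref{thm:main}(a) shows that a monotone selector behaves like an online stopping rule on the scales of its input. Stopping rules also underlie the lower bound of \cite{CLNSS24} for private counting, although the argument there is different. Finally, the Ramsey argument in Section~\ref{sec:lower} is in the spirit of Alon et al.\ \cite{ALMM19}.

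\section{Directed Triangle-Cast}\label{sec:dir}
Fix a fractional labeling on $[K]$, $K\ge2$, that is compatible with $x$. Let $D=\lceil\log_2K\rceil$, let $\eta>0$ be a parameter, and put $\beta=2\ln(1+1/\eta)$. We draw thresholds $\theta\in(1/2,1]$ according to
\begin{equation}\label{eq:theta}
\Pr[\theta>y]=\eta\big(e^{\beta(1-y)}-1\big)\qquad(1/2\le y\le1).
\end{equation}
The density of $\theta$ at $y$ is $\beta(\Pr[\theta>y]+\eta)$, which decreases with $y$. We run the following procedure on $(V,1,K)$.

\algobox{\underline{\textsc{Directed-Half-Rounding}$(W,a,b)$}\\[3pt]
if $a=b$, give label $a$ to every vertex of $W$ and stop\\
$c\leftarrow\lfloor(a+b)/2\rfloor$\\
draw a fresh $\theta$ according to \eqref{eq:theta}\\
$A_1\leftarrow\{v\in W: F_v(c)\ge\theta\}$\\
$A_2\leftarrow\{v\in W: 1-F_v(c)\ge\theta\}$\\
give label $c$ to every vertex of $U=W\setminus(A_1\cup A_2)$\\
recurse on $(A_1,a,c)$ and on $(A_2,c+1,b)$}

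\begin{theorem}\label{thm:dirround}
The labeling produced is admissible, and it cuts each edge $e$ with probability at most $\beta(1+\eta D)x_e$.
\end{theorem}

Consider a call with $a<b$. The sets $A_1$ and $A_2$ are disjoint because $\theta>1/2$. An edge $e=(u,v)$ is \emph{live} in the call if $u,v\in W$. A live edge \emph{exits} unless both ends are in $A_1$ or both are in $A_2$. It is \emph{forward} if $u\in A_1$ and $v\notin A_1$, or if $u\notin A_2$ and $v\in A_2$.

\begin{lemma}\label{lem:charge}
If $e$ is live in a call, then over the threshold of that call
\[
\Pr[e\text{ is forward}]\le\beta x_e\big(\Pr[e\text{ exits}]+\eta\big).
\]
\end{lemma}
\begin{proof}
Let $p=F_u(c)$, $q=F_v(c)$ and $\phi(y)=\max\{y,1-y\}$. The edge is forward only if $\theta\in(q,p]$ or $1-\theta\in[q,p)$. So we may assume $q<p$, and a forward edge has $\theta\in\phi([q,p])$. This set is an interval of length at most $p-q\le x_e$. Let $y_0$ be its left end. Since the density of $\theta$ decreases,
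\[
\Pr[e\text{ is forward}]\le\beta x_e\big(\Pr[\theta>y_0]+\eta\big).
\]
If both ends are in $A_1$ then $\theta\le q$, and if both are in $A_2$ then $\theta\le1-p$. In either case $\phi\ge\theta$ on all of $[q,p]$, so $\theta\le y_0$. Hence $e$ exits whenever $\theta>y_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirround}]
In every call, each $v\in W$ satisfies $F_v(a-1)<1$ and $F_v(b)>0$. This holds initially, and it is preserved because $F_v(c)>0$ on $A_1$ and $F_v(c)<1$ on $A_2$. So the labels assigned when $a=b$ are admissible. A vertex $v\in U$ has $0<F_v(c)<1$, so $c$ is admissible for it.

Within a call, the final labels are at most $c$ on $A_1$, equal to $c$ on $U$, and greater than $c$ on $A_2$. An edge that exits without being forward is therefore not cut. An edge that never exits has equal labels at its ends. Thus a cut edge is forward in some call. Each edge is live in at most $D$ calls and exits in at most one. Summing Lemma~\ref{lem:charge} over the depths of the recursion, conditioned each time on the earlier thresholds, gives the bound.
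\end{proof}

\noindent\textbf{Derandomization and the choice of $\eta$:}
Write $\vol(E')=\sum_{e\in E'}w_ex_e$. By Lemma~\ref{lem:charge}, each call has a threshold for which
\[
w(\text{forward edges})\le\beta\big(\vol(\text{exiting edges})+\eta\vol(\text{live edges})\big).
\]
The thresholds produce only $O(|W|)$ different partitions, so we can try them all and minimize the ratio of the two sides. (If the live edges have volume zero, any threshold works.) Summing over the calls bounds the cost by $\beta(1+\eta D)\vol(E)$.

Apply this to the labeling \eqref{eq:cdf} for an optimal $x$. With $\eta=1/D$ the ratio is $4\ln(D+1)$. With $\eta=1/(D\lceil\ln(D+1)\rceil)$ it is $(2+o(1))\ln\ln k$. This proves the upper bound in Theorem~\ref{thm:dir}.

\section{Undirected Triangle-Cast}\label{sec:und}
Let $K_0=3$ and $K_j=2^{K_{j-1}-1}$. By induction $K_j\ge\tow(j)+2$. For each $j$ we define a procedure that rounds fractional labelings with $K\le K_j$ labels. For $j=0$ it draws $\theta$ uniformly from $(0,1)$ and gives $v$ the least label $c$ with $F_v(c)\ge\theta$.

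For $j\ge1$ let $D=\lceil\log_2K\rceil$, so that $D+1\le K_{j-1}$. Pad the label set to $[2^D]$ with labels of mass zero; these are never admissible. For $0\le h\le D$, divide the labels into consecutive \emph{blocks of level $h$}, each of size $2^h$. Let $B_h(c)$ be the level-$h$ block containing $c$. For $h\ge1$, an \emph{$h$-candidate} is the first or last label of a block of level $h-1$. Every label is a $0$-candidate. Thus a level-$h$ block contains at most four $h$-candidates. Define
\[
m_v(h)=\max_c\mu_v(B_h(c)),\qquad
\sigma_v(h,c)=\min\big\{\mu_v(B_h(c)),\ F_v(c),\ 1-F_v(c-1)\big\}.
\]

\algobox{\underline{\textsc{Level-Rounding}$(j,F)$, for $j\ge1$}\\[3pt]
$\eps\leftarrow\eps_j=1/(j+1)^2$\\
$F'_v(h)\leftarrow(m_v(h)-\eps)/(1-2\eps)$, truncated to $[0,1]$, for all $v$ and $0\le h\le D$\\
round $F'$ by procedure $j-1$ to obtain a level $h(v)\in\{0,\dots,D\}$ for each $v$\\
draw a fresh $\theta$ uniformly from $[\eps/4,\eps/2]$\\
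give each $v$ the least $h(v)$-candidate $c$ with $\sigma_v(h(v),c)\ge\theta$}

Since $m_v$ is non-decreasing and $m_v(D)=1$, each $F'_v$ is a distribution function on the $D+1$ levels.

\begin{theorem}\label{thm:undround}
Suppose that $K\le K_j$ and that $F$ is compatible with $x$ in an undirected graph. Procedure $j$ returns an admissible labeling that cuts each edge $e$ with probability at most $\alpha_jx_e$, where $\alpha_j=O(2^j)$.
\end{theorem}

We first check that the last step of the procedure is possible.

\begin{lemma}\label{lem:cand}
If level $h$ is admissible for $v$ with respect to $F'$, then some $h$-candidate $c$ has $\sigma_v(h,c)\ge\eps/2$.
\end{lemma}
\begin{proof}
Admissibility gives $m_v(h)>\eps$ and, if $h\ge1$, also $m_v(h-1)<1-\eps$. Let $J$ be the interval of labels $c$ with $F_v(c)\ge\eps/2$ and $1-F_v(c-1)\ge\eps/2$. It omits a prefix and a suffix of mass less than $\eps/2$ each, so $\mu_v(J)>1-\eps$. Take a level-$h$ block $B$ with $\mu_v(B)>\eps$. It meets $J$, and it suffices to find a candidate in $B\cap J$. For $h=0$ this is immediate. For $h\ge1$, let $B'$ be a half of $B$ that meets $J$. As $\mu_v(B')<1-\eps$, the interval $J$ is not contained in $B'$. So $J$ contains the first or last label of $B'$.
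\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undround}]
We use induction on $j$. For $j=0$ the labeling is admissible. An edge $e=uv$ is cut only if $\theta$ lies between $F_u(c)$ and $F_v(c)$ for some $c<K\le3$, so we may take $\alpha_0=2$.

Let $j\ge1$. The mass of a block is a difference of two values of $F$, so $|\mu_u(B)-\mu_v(B)|\le2x_e$ for every block $B$. Hence $|m_u(h)-m_v(h)|\le2x_e$ and $|\sigma_u(h,c)-\sigma_v(h,c)|\le2x_e$. In particular $F'$ is compatible with the lengths $2x/(1-2\eps)$. By induction the levels $h(v)$ are admissible, and
\[
\Pr[h(u)\ne h(v)]\le\frac{2\alpha_{j-1}}{1-2\eps}\,x_e.
\]
By Lemma~\ref{lem:cand} every vertex receives a label. The label is admissible because its score $\sigma_v$ is positive.

Now fix the levels and suppose $h(u)=h(v)=h$. The labels differ only if $\theta$ lies between $\sigma_u(h,c)$ and $\sigma_v(h,c)$ for some $h$-candidate $c$. Such a candidate is in a level-$h$ block of mass at least $\eps/4$ under $\mu_u$ or $\mu_v$. There are at most $8/\eps$ such blocks, and so at most $32/\eps$ such candidates. Each contributes probability at most $2x_e/(\eps/4)$. We may therefore take
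\[
\alpha_j=\frac{2\alpha_{j-1}}{1-2\eps_j}+\frac{256}{\eps_j^2}.
\]
Dividing by $2^j$ and unrolling gives
\[
\frac{\alpha_j}{2^j}\le\Big(2+256\sum_{i\ge1}\frac{(i+1)^4}{2^i}\Big)\prod_{i\ge1}\Big(1-\frac2{(i+1)^2}\Big)^{-1}=O(1).\qedhere
\]
\end{proof}

For $j=\log^*k$ we have $k+1\le K_j$. Applying the theorem to \eqref{eq:cdf} proves the upper bound in Theorem~\ref{thm:und}.

\section{Gap Instances and Hardness}\label{sec:lower}
In this section we derive the lower bounds, taking Theorem~\ref{thm:main} as given. All our instances are built from the following proposition. An added edge is \emph{heavy} if its weight exceeds the total weight of the original edges.

\begin{prop}\label{prop:intervals}
Let $G=(V,E)$ be a weighted graph, directed or undirected, in which each vertex $v$ has a non-empty integer interval $[a_v,b_v]$. In polynomial time one can build a \TC{} instance with $k=2|V|$ such that:
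\begin{enumerate}
\item[(i)] $\opt$ is the least cost of a labeling of $G$ with $\ell(v)\in[a_v,b_v]$ for all $v$, and any feasible cut yields such a labeling of no greater cost;
\item[(ii)] $\optf\le\sum_ew_ex_e$ for all lengths $x$ on $G$ such that $\dist_x(u,v)\ge1$ whenever $b_u<a_v$.
\end{enumerate}
\end{prop}
\begin{proof}
For each $v$ add a source with a heavy edge to $v$, and a sink with a heavy edge from $v$. Give the source the key $b_v+1/2$ and the sink the key $a_v$. Sort the $2|V|$ new vertices by key. If the $i$th is a source, call it $s_i$ and add an isolated vertex $t_i$. Otherwise call it $t_i$ and add an isolated vertex $s_i$. The source of $u$ must now be separated from the sink of $v$ exactly when $b_u<a_v$. Giving length zero to the heavy edges proves (ii).

A labeling as in (i) has $\ell(u)<\ell(v)$ whenever $b_u<a_v$, so its cut edges are feasible. Conversely, let $E'$ be a feasible cut. We may assume $E'\subseteq E$, since $E$ is feasible and cheaper than a heavy edge. Let $\ell(u)$ be the maximum of $a_v$ over all $v$ reachable from $u$ in $G-E'$, including $u$. Then $\ell(u)\ge a_u$, and feasibility gives $\ell(u)\le b_u$. Only edges of $E'$ are cut by $\ell$.
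\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:dir} and~\ref{thm:und}]
Take a distribution from Theorem~\ref{thm:main}. Let $V=Q(K,n)$ and give $q$ the interval $[q_1,q_n]$. The labelings in Proposition~\ref{prop:intervals} are then the selectors, and the resulting instance has at most $2K^n$ sources.

For the undirected instance use part (b). Join each pair $(u,v)$ by an edge of length $1/n$ whose weight is the probability of the pair. For the directed instance use part (a), and add such an edge in both directions. In the directed instance also add an edge $(u,v)$ of weight $1$ and length $0$ whenever $v\le u$.

An edge $(u,v)$ of length $1/n$ has $v_i\le u_{i+1}$ for all $i<n$. An edge of length $0$ has $v_i\le u_i$ for all $i$. Hence a path from $u$ to $v$ of length $t/n<1$ gives $v_1\le u_{1+t}\le u_n$. So the lengths satisfy (ii), and $\optf$ is at most $1/n$ in the undirected instance and $2/n$ in the directed one.

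In the undirected instance every selector costs at least $1/2$. Thus $\gund(\tow(j+5))\ge2^{j-1}$ for all $j\ge1$. Taking $j=\log^*k-6$ gives $\gund(k)\ge2^{\log^*k-7}$ for large $k$.

In the directed instance a selector that is not monotone costs at least $1$, and a monotone one costs at least $1/3$. Since $2K^n\le2^{7^n}$ for large $n$, we get $\gdir(2^{7^n})\ge n/6$ for all large even $n$. Hence $\gdir(k)=\Omega(\log\log k)$. Both optima are continuous in the weights, so the weights may be made rational at an arbitrarily small loss.
\end{proof}

\noindent\textbf{From gaps to hardness:}
We need two known theorems. For a finite set $\Gamma$ of relations on a finite domain, $\textsc{Min-CSP}(\Gamma)$ asks for an assignment that minimizes the weight of the violated constraints. Its \emph{basic LP} chooses a distribution of values for each variable, and a distribution of tuples with those marginals for each constraint. It minimizes the weighted sum of the probabilities of violation.

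\begin{theorem}[\cite{CM17}]\label{thm:cm}
Assume UGC and $\mathrm{P}\ne\mathrm{NP}$. Let $H$ be a fixed bipartite demand graph with all edges directed from one side to the other, and let $\alpha_H$ be its worst-case flow-cut gap. For every $\eps>0$, directed multicut with demand graph $H$ has no polynomial-time $(\alpha_H-\eps)$-approximation.
\end{theorem}

\begin{theorem}[\cite{EVW13}; see \cite{DKM18} for this formulation]\label{thm:evw}
Assume UGC and $\mathrm{P}\ne\mathrm{NP}$. If $\Gamma$ contains the equality relation and $c$ is smaller than the integrality gap of the basic LP, then $\textsc{Min-CSP}(\Gamma)$ has no polynomial-time $c$-approximation.
\end{theorem}

The undirected case needs one more fact about selectors. We identify an $n$-subset of $[K]$ with its increasing sequence.

\begin{lemma}\label{lem:ramsey}
For all $n\ge1$ and $\eps>0$ there are $K$ and a distribution on $(n+1)$-subsets $T$ of $[K]$ such that each selector is constant on the $n$-subsets of $T$ with probability at most $\eps$.
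\end{lemma}
\begin{proof}
Suppose this fails for a large $K$. By the minimax theorem there is a random selector $\ell$ that, for every $T$, is constant on the $n$-subsets of $T$ with probability greater than $\eps$. For $T=\{c_0<\dots<c_n\}$ let $f_i(T)=\Pr[\ell(T-c_i)\le c_i]$. Put $\delta=\eps/(n+1)$ and color $T$ by the vector $(\lfloor f_i(T)/\delta\rfloor)_{i=0}^n$. The number of colors does not depend on $K$. By Ramsey's theorem there are labels
\[
d_0<c_0<d_1<c_1<\dots<c_n<d_{n+1}
\]
whose $(n+1)$-subsets all have the same color. For $T=\{c_0,\dots,c_n\}$ and every $i$,
\[
\Pr[d_i<\ell(T-c_i)\le d_{i+1}]=f_i(T-c_i+d_{i+1})-f_i(T-c_i+d_i)\le\delta.
\]
If $\ell$ is constant on the $n$-subsets of $T$, the common value lies in some $(d_i,d_{i+1}]$, and so one of these $n+1$ events occurs. This has probability at most $\eps$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
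The directed statement follows from Theorems~\ref{thm:dir} and~\ref{thm:cm}.

For the undirected statement, take $K$ and the distribution from Lemma~\ref{lem:ramsey}. Let $\Gamma$ consist of equality on $[K]$ and all non-empty intervals, viewed as unary relations. Then $\textsc{Min-CSP}(\Gamma)$ reduces to undirected \TC{} by Proposition~\ref{prop:intervals}(i). Each variable becomes a vertex with interval $[1,K]$, and each equality constraint becomes an edge. Each unary constraint becomes a new vertex with that interval, joined to its variable by an edge of the constraint's weight.

It remains to bound the gap of the basic LP. We use overlapping copies of the gap example of \cite{KT02}. Take one variable for each $n$-subset $P$, with a constraint of weight $1$ that its value lie in $[\min P,\max P]$. For each $T$, put an equality constraint of weight $\Pr[T]/n$ between every two of its $n$-subsets. Give $P$ the uniform distribution on its own elements. This violates no unary constraint, and each equality can be coupled to fail with probability $1/n$. So the LP value is at most $\binom{n+1}2/n^2=(n+1)/(2n)$.

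An integral assignment either violates a unary constraint or is the restriction of a selector. In the second case, with probability at least $1-\eps$ it is not constant on the $n$-subsets of $T$, and then it violates at least $n$ of their equalities. In both cases it costs at least $1-\eps$. The gap is thus at least $2(1-\eps)n/(n+1)$, which is arbitrarily close to $2$. Theorem~\ref{thm:evw} completes the proof.
\end{proof}

Corollary~\ref{cor:class} follows from another application of Ramsey's theorem, given in Appendix~\ref{app}.

\section{Proof of Main Theorem}
We now prove Theorem~\ref{thm:main}. Each part rests on one key lemma. We state the two lemmas, deduce the theorem, and prove the lemmas in Sections~\ref{sec:zones} and~\ref{sec:double}.

\paragraph{The construction for monotone selectors:}
Each sequence will consist of pairs of points placed symmetrically about a center, at rapidly decreasing random radii. One sequence uses the odd-numbered radii and the other the even-numbered ones. We will show that the distance from the selected label to the center usually reveals this parity.

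Let $n$ be even and large. Throughout, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly over selectors. Set
\[
C=n^2,\qquad R=2^{5^n},\qquad M=n^3R,\qquad\lambda_i=4^{i-n-2}/n\quad(1\le i\le n+2).
\]
Let $\xi_1,\dots,\xi_{n+2}\in(0,1]$ be independent, with $\Pr[\xi_i<a]=\min\{1,a\}^{\lambda_i}$ for $a\ge0$. Define
\[
\rho_i=R\,\xi_1\cdots\xi_i,\qquad r_i=\lfloor\rho_i\rfloor,\qquad\Delta=\lceil8C\rho_{n+1}\rceil\le8CR.
\]
Let $I=\{i_1<\dots<i_{n/2}\}$ be the set of odd indices or the set of even indices in $[n]$. For an integer $z$ let
\[
q_I(z)=\big(z-r_{i_1},\dots,z-r_{i_{n/2}},\ z+r_{i_{n/2}},\dots,z+r_{i_1}\big).
\]
We only use centers with $1-R\le z\le M+8CR$. All entries then lie in $\{-M+1,\dots,2M\}$, and we take this translate of $[3M]$ as the label set. Thus $K=3M\le2^{6^n}$. Finally, define the \emph{zones}
\[
Z_i=(15C\rho_{i+1},\,3C\rho_i]\quad(1\le i\le n),\qquad Z_\infty=[0,\,2C\rho_{n+1}].
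\]

\begin{lemma}\label{lem:zones}
Let $\ell$ be a monotone selector, and let $I$ be the odd or the even indices in $[n]$. Let $z$ be uniform in $[M]$ and independent of the $\xi_i$. With probability at least $3/4-o(1)$,
\[
|\ell(q_I(z))-z|\in Z_\infty\cup\bigcup_{i\in I}Z_i.
\]
\end{lemma}

\paragraph{The construction for arbitrary selectors:}
Here we proceed by induction. Each step doubles the length of the sequences and exponentiates the number of labels. Call a distribution on interlacing pairs \emph{$p$-separating} if $\Pr[\ell(u)\ne\ell(v)]\ge p$ for every selector $\ell$.

\begin{lemma}\label{lem:double}
Let $B\ge2$ be an integer. If $Q(L,n)$ has a $p$-separating distribution, then $Q(B^L,2n)$ has a $(p-2/B)$-separating distribution.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Draw $z$ uniformly from $[M]$, independently of the $\xi_i$, and let
\[
u=q_{\mathrm{odd}}(z),\qquad v=q_{\mathrm{even}}(z+\Delta).
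\]
Let $\mathcal G$ be the event that $\rho_{n+1}\ge1$ and that $\xi_i\le1/(10C)$ for all $i$. We have $\Ex[\ln(1/\xi_i)]=1/\lambda_i$ and $\Pr[\xi_i>1/(10C)]\le\lambda_i\ln(10C)$. Markov's inequality and a union bound give
\[
\Pr[\mathcal G\text{ fails}]\le\frac{\sum_i1/\lambda_i}{\ln R}+\ln(10C)\sum_i\lambda_i
\le\frac{n4^{n+2}}{5^n\ln2}+\frac{4\ln(10n^2)}{3n}=o(1).
\]

Suppose $\mathcal G$ holds. Then $8C\rho_{n+1}\le\Delta\le9C\rho_{n+1}$. For $i<n$ we get $r_{i+1}+\Delta\le10C\rho_{i+1}\le\rho_i$, and so $r_{i+1}+\Delta\le r_i$ by integrality. Therefore
\begin{multline*}
z-r_1\le z+\Delta-r_2\le z-r_3\le\dots\le z-r_{n-1}\le z+\Delta-r_n\\
\le z+\Delta+r_n\le z+r_{n-1}\le\dots\le z+\Delta+r_2\le z+r_1.
\end{multline*}
Terms $2j-1$ and $2j$ of this chain are $u_j$ and $v_j$ in some order. Hence $u$ and $v$ interlace.

Fix a monotone selector $\ell$. Let $y=\ell(u)-z$ and $y'=\ell(v)-(z+\Delta)$. Given the $\xi_i$, the distribution of $z+\Delta$ is within total variation distance $\Delta/M\le8/n$ of the uniform distribution on $[M]$. So Lemma~\ref{lem:zones} applies to both sequences, with an extra error $o(1)$ for $v$. With probability at least $1/2-o(1)$, then, three things hold: $\mathcal G$ occurs, $|y|$ lies in $Z_\infty$ or an odd zone, and $|y'|$ lies in $Z_\infty$ or an even zone.

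In this event we claim that $y-y'\ne\Delta$, which means $\ell(u)\ne\ell(v)$. If both zones are $Z_\infty$, then $|y-y'|\le4C\rho_{n+1}<\Delta$. Otherwise the two zones have different indices; let $i\le n$ be the smaller one. One of $|y|,|y'|$ exceeds $15C\rho_{i+1}$ and the other is at most $3C\rho_{i+1}$. So $|y-y'|>12C\rho_{n+1}>\Delta$. This proves the claim, and the distribution of $(u,v)$ conditioned on $\mathcal G$ satisfies (a).

(b) In $Q(2,1)$ the single pair $((1),(2))$ is $1$-separating. Put $L_0=2$ and apply Lemma~\ref{lem:double} repeatedly, with $B=2^{i+2}$ in step $i$. After $j$ steps the sequences have length $2^j$, and the number of labels is $L_j=2^{(j+2)L_{j-1}}$. The separation probability is at least $1-\sum_{i\ge1}2^{-i-1}=1/2$.

We have $L_1=64$, so $L_1^3\le\tow(5)$. For $j\ge2$ we have $\log_2(L_j^3)=3(j+2)L_{j-1}\le L_{j-1}^3$. By induction $L_j^3\le\tow(j+4)$. Since $2^j\le L_j$, the logarithm of $2L_j^{2^j}$ is $1+2^j\log_2L_j\le L_j^3$. Hence $2L_j^{2^j}\le\tow(j+5)$.
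\end{proof}

\subsection{Proof of Lemma~\ref{lem:zones}}\label{sec:zones}
Write $y=\ell(q_I(z))-z$. For $i\in I$, let $q^i(z)$ be obtained from $q_I(z)$ by replacing every radius $r_j$ with $j>i$ by $0$. Let $g_i(z)=\ell(q^i(z))$ and $y_i=g_i(z)-z$. Then $y_i$ is determined by $z,\xi_1,\dots,\xi_i$, and $y_i=y$ for the last index $i$ of $I$. We first show that $y_i$ predicts $y$ up to the scale of the first omitted radius. This is the only use of monotonicity.

\begin{prop}\label{prop:predict}
With probability at least $1-3/n$, we have $|y-y_i|\le C\rho_{i+2}$ for all $i\in I$.
\end{prop}
\begin{proof}
Fix $i$ and all the $\xi_j$, and put $r=r_{i+2}$. Both $q_I(z)$ and $q^i(z)$ lie coordinatewise between $q^i(z-r)$ and $q^i(z+r)$. By monotonicity, $|y-y_i|\le g_i(z+r)-g_i(z-r)$. The sum of the right side over $z$ telescopes:
\[
\sum_{z=1}^M\big(g_i(z+r)-g_i(z-r)\big)=\sum_{z=1-r}^{r}\big(g_i(z+M)-g_i(z)\big)\le2r\cdot3M.
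\]
So $\Ex_z|y-y_i|\le6\rho_{i+2}$. By Markov's inequality the bound for $i$ fails with probability at most $6/C$. A union bound over the $n/2$ indices completes the proof.
\end{proof}

Now examine the indices of $I$ in increasing order, and \emph{stop} at the first $i$ with $|y_i|>2C\rho_{i+2}$, if there is one. Call the stop \emph{clear} if moreover $|y_i|>16C\rho_{i+1}$. Since $y_i$ is fixed before $\rho_{i+1}$ is drawn, most stops are clear.

\begin{prop}\label{prop:clear}
With probability at least $\frac34\cdot8^{-1/n}$, either there is no stop or the stop is clear.
\end{prop}
\begin{proof}
Fix $i\in I$. Whether we stop before $i$ is determined by $z,\xi_1,\dots,\xi_i$, because earlier indices of $I$ are at most $i-2$. Condition on values of these variables for which there is no earlier stop, and let $a=|y_i|/(16C\rho_i)$. We stop at $i$ exactly when $\xi_{i+1}\xi_{i+2}<8a$. We have a clear stop at $i$ exactly when $\xi_{i+1}<a$.

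Put $\lambda=\lambda_{i+1}\le1/n$. For every $b\ge1$ we have $\Pr[\xi_{i+1}<ba]\le b^\lambda\Pr[\xi_{i+1}<a]$. Also $\Ex[\xi_{i+2}^{-\lambda}]=\lambda_{i+2}/(\lambda_{i+2}-\lambda)=4/3$. Taking $b=8/\xi_{i+2}$ and using independence,
\[
\Pr[\xi_{i+1}\xi_{i+2}<8a]\le\Ex\big[(8/\xi_{i+2})^\lambda\big]\Pr[\xi_{i+1}<a]\le\tfrac43\cdot8^{1/n}\Pr[\xi_{i+1}<a].
\]
Remove the conditioning and sum over $i$. This gives $\Pr[\text{clear stop}]\ge\frac34\cdot8^{-1/n}\Pr[\text{stop}]$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:zones}]
The events of Propositions~\ref{prop:predict} and~\ref{prop:clear} hold together with probability at least $3/4-o(1)$. Assume that they do. If there is no stop, the last index $i\ge n-1$ of $I$ gives $|y|=|y_i|\le2C\rho_{i+2}\le2C\rho_{n+1}$. So $|y|\in Z_\infty$.

Otherwise there is a clear stop at some $i\in I$, and $|y|\ge|y_i|-C\rho_{i+2}>15C\rho_{i+1}$. If $i$ is the first index of $I$, then $|y|\le r_i\le\rho_i$ because $\ell$ is a selector. If it is not, then we did not stop at $i-2$, and so $|y|\le|y_{i-2}|+C\rho_i\le3C\rho_i$. In both cases $|y|\in Z_i$.
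\end{proof}

\subsection{Proof of Lemma~\ref{lem:double}}\label{sec:double}
As in \cite{BNSV15,CLNSS23}, the old labels become the levels of a tree whose leaves are the new labels.

\begin{proof}[Proof of Lemma~\ref{lem:double}]
For $0\le h\le L$, divide $[B^L]$ into consecutive blocks of size $B^h$, which we call the blocks of level $h$. Let $[a_z(h),b_z(h)]$ be the level-$h$ block containing $z$. For $q\in Q(L,n)$ define
\[
\Phi_z(q)=\big(a_z(q_n),\dots,a_z(q_1),\ b_z(q_1),\dots,b_z(q_n)\big)\in Q(B^L,2n).
\]
Draw $(u,v)$ from the given distribution, draw $z$ uniformly and independently from $[B^L]$, and output $(\Phi_z(u),\Phi_z(v))$. This pair interlaces. Within each half of the sequence, this holds because $a_z$ is non-increasing and $b_z$ is non-decreasing. Between the two halves, it holds because $a_z(h)\le z\le b_z(h')$ for all $h,h'$.

Let $\ell$ be a selector on $Q(B^L,2n)$. Let $h_z(q)$ be the least level at which $\ell(\Phi_z(q))$ and $z$ share a block. Since $\ell$ is a selector, $h_z(q)\le q_n$. For fixed $q$, the sequence $\Phi_z(q)$ depends only on the level-$q_1$ block of $z$. Given that block, $z$ is equally likely to lie in each of its $B$ sub-blocks of level $q_1-1$. At most one of them contains $\ell(\Phi_z(q))$. Hence $\Pr_z[h_z(q)<q_1]\le1/B$.

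For each $z$, the map $\ell_z(q)=\max\{q_1,h_z(q)\}$ is a selector on $Q(L,n)$. If $\ell(\Phi_z(u))=\ell(\Phi_z(v))$ then $h_z(u)=h_z(v)$. In that case $\ell_z(u)=\ell_z(v)$ unless $h_z(u)<u_1$ or $h_z(v)<v_1$. Therefore
\[
p\le\Pr[\ell_z(u)\ne\ell_z(v)]\le\Pr[\ell(\Phi_z(u))\ne\ell(\Phi_z(v))]+2/B.\qedhere
\]
\end{proof}

\section{Conclusions and Open Problems}
We have determined both flow-cut gaps up to constant factors. We did not optimize the constant in the directed lower bound, and we do not know whether the leading constant $2$ in Theorem~\ref{thm:dir} is best possible. Since the connection in \cite{CKKV15} bounds the advantage of network coding from above, our lower bound does not show that this advantage is unbounded.

Corollary~\ref{cor:class} concerns directed graphs. Its proof does not carry over to undirected graphs, where demands between two sources or two sinks cannot be ignored. Is the undirected gap bounded on every class of demand graphs that excludes, as induced subgraphs, some matching and some \TC{} demand graph? For directed demand graphs with $k$ vertices and no induced matching of a fixed size, it would be interesting to know how fast the gap can grow with $k$.

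\appendix
\section{Omitted proofs}\label{app}
Each reduction below adds new vertices and heavy edges. Each preserves the integral optimum. None increases the fractional optimum, since the heavy edges can be given length zero.

\begin{proof}[Equivalence of directed \TC{} and \LC{} (noted in \cite{CM17})]
Given a \LC{} instance, add new terminals and heavy edges $(s_i,\tau_i)$ and $(\tau_{i+1},t_i)$ for $i\in[k]$. The paths from $s_i$ to $t_j$ with $i\le j$ are exactly the extensions of the paths from $\tau_i$ to $\tau_{j+1}$.

Given a \TC{} instance, add new terminals and heavy edges $(\tau_i,s_i)$ and $(t_i,\tau_{i+1})$ for $i\in[k]$. A path from $s_i$ to $t_j$ with $i\le j$ extends to a forbidden path. Conversely, on any forbidden path some two consecutively visited new terminals have increasing indices. The part between them contains a path of $G$ from some $s_i$ to some $t_j$ with $i\le j$.
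\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
If some $r$-matching-extension is excluded, the gap bound and the algorithm are those of \cite{CM17} quoted in the introduction. Otherwise fix $k$, and take $H\in\mathcal H$ with an induced $r$-matching-extension for a sufficiently large $r$.

Say that indices $i$ and $j$ conflict if $s_i=t_j$ or $s_j=t_i$. No index conflicts with itself, and each conflicts with at most two others. So we can keep at least $r/3$ indices whose sources and sinks are all distinct. Color each pair $i<j$ of these according to whether $(s_i,t_j)\in H$. Ramsey's theorem gives $k$ indices on which the color is constant. The demands from their sources to their sinks form a graph $H'$ that is either a matching or the \TC{} demand graph.

Take any instance with demand graph $H'$, and write its terminals as $s'_i,t'_i$. Add the vertices of $H$ as new vertices, with heavy edges $(s_i,s'_i)$ and $(t'_i,t_i)$ for the $k$ chosen indices. A path between two new vertices must run from a chosen source to a chosen sink, with no new vertex in between. So only the demands in $H'$ matter, and we have an equivalent instance with demand graph $H$.

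The gap of $H'$ is $k$ if it is a matching \cite{SSZ04}, and $\Omega(\log\log k)$ otherwise by Theorem~\ref{thm:dir}. Theorem~\ref{thm:cm} applies to $H'$ in both cases. Since $k$ was arbitrary, the gap is unbounded on $\mathcal H$, and under the stated assumptions there is no constant-factor approximation.
\end{proof}

\end{document}
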